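\documentclass[10pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{question}[proposition]{Question}

\numberwithin{equation}{section}

\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Uc}{\mathcal{U}}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}

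\begin{document}

\title[Convex domains without negatively pinched K\"ahler metrics]{Convex domains with no complete K\"ahler metric of negatively pinched holomorphic sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n \geq 7$ we construct a smoothly bounded convex domain in $\Cb^n$ which has no complete K\"ahler metric of negatively pinched holomorphic sectional curvature, and we show that a generic bounded convex domain has none either. The obstruction comes from a fourth order inequality for K\"ahler potentials on tube domains.
\end{abstract}

\maketitle

\section{Introduction}

Does every bounded convex domain in $\Cb^n$ carry a complete K\"ahler metric whose holomorphic sectional curvature lies between two negative constants? In this paper we show that the answer is no when $n \geq 7$.

Such metrics exist on bounded symmetric domains, on polytopes (Example~\ref{ex:polytope}), and on convex Thullen domains~\cite{Bl}. They also exist on every bounded strongly pseudoconvex domain~\cite{Ba} and on the symmetrized bidisc~\cite{CY}. Wu and Yau~\cite{WY} proved that a manifold with such a metric has a complete K\"ahler--Einstein metric of bounded curvature which is bi-Lipschitz to the Kobayashi metric. These consequences cannot rule out a bounded convex domain. Indeed, every such domain is uniformly squeezing, its K\"ahler--Einstein metric has bounded geometry, and its Bergman, Carath\'eodory, Kobayashi and K\"ahler--Einstein metrics are all bi-Lipschitz to one another~\cite{F,KZ,Ye}.

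The earlier negative results for convex domains concern either a stronger curvature condition or one particular metric. Yang~\cite{Ya} excluded negatively pinched \emph{bisectional} curvature on polydiscs. In the work closest to ours, Bracci, Gaussier and Zimmer~\cite{BGZ} extended this to convex domains whose boundary contains an analytic disc, or is smooth and of infinite type. They also showed that sufficiently tight pinching of the holomorphic sectional curvature forces a bounded $C^{2,\alpha}$ convex domain to be strongly pseudoconvex. Their obstruction in the bisectional case is a bidisc in a rescaling limit, and the bidisc does have negatively pinched holomorphic sectional curvature. D'Atri~\cite{D} found homogeneous Siegel domains whose Bergman metric has some positive holomorphic sectional curvature, but this does not exclude other metrics. For non-existence results on pseudoconvex domains see~\cite[Section 1]{WY} and~\cite{C}. To our knowledge, no bounded convex domain was known on which every pinching constant is impossible.

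We will rule out nonpositive curvature as well, within the bi-Lipschitz class of the Kobayashi metric. Let $H(g)$ denote the holomorphic sectional curvature of a K\"ahler metric $g$.

\begin{theorem}\label{thm:main}
For every $n \geq 7$ there is a bounded convex domain $\Omega \subset \Cb^n$ with $C^\infty$ boundary, strongly convex at all boundary points but one, such that
\begin{itemize}
\item[$(\ast)$] no K\"ahler metric $g$ on $\Omega$ with $H(g) \leq 0$ is bi-Lipschitz to the Kobayashi metric.
\end{itemize}
Moreover, $(\ast)$ holds on a dense $G_\delta$ subset of the space of bounded convex domains in $\Cb^n$, endowed with the Hausdorff distance.
\end{theorem}

Combined with the Schwarz lemma (Lemma~\ref{lem:schwarz}), this answers the opening question.

\begin{corollary}\label{cor:pinched}
The domains in Theorem~\ref{thm:main} have no complete K\"ahler metric with $H(g) \leq -1$ and Ricci curvature bounded below. In particular, they have no complete K\"ahler metric of negatively pinched holomorphic sectional curvature.
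\end{corollary}

So the converse of the Wu--Yau theorem fails even for smoothly bounded, uniformly squeezing domains. The proof also shows that on strongly convex domains, where pinched metrics always exist, the pinching cannot be bounded in terms of the dimension.

\begin{corollary}\label{cor:nonuniform}
Let $n \geq 7$ and $B \geq 1$. Arbitrarily close to the unit ball of $\Cb^n$ in the Hausdorff distance, there are strongly convex domains with real analytic boundary which have no complete K\"ahler metric with $-B \leq H(g) \leq -1$.
\end{corollary}

To prove these results we use a quantitative form of $(\ast)$ which passes to affine slices. For a convex domain $\Omega \subset \Cb^n$, $z \in \Omega$ and $v \in \Cb^n$, set
\[
\rho_\Omega(z;v) = \inf\{ \lambda > 0 : z + \zeta v \in \Omega \text{ for all } \zeta \in \Cb \text{ with } \abs{\zeta} \leq 1/\lambda\}.
\]
The Kobayashi metric satisfies $\frac12 \rho_\Omega \leq k_\Omega \leq \rho_\Omega$; see for instance~\cite[Section 3]{BGZ}.

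\begin{definition}
Let $\Lambda \geq 1$. A K\"ahler metric $g$ on a convex domain $\Omega$ is \emph{$\Lambda$-controlled} if $H(g) \leq 0$ and
\[
\Lambda^{-1} \rho_\Omega(z;v)^2 \leq g_z(v,v) \leq \Lambda \rho_\Omega(z;v)^2
\]
for all $z \in \Omega$ and $v \in \Cb^n$.
\end{definition}

The main step is to exclude one value of $\Lambda$ at a time, on all convex domains close to a suitable tube.

\begin{proposition}\label{prop:tube}
For every $\Lambda \geq 1$ there is a Lipschitz convex function $F : \Rb^6 \to \Rb$, attaining its minimum, such that the tube
\[
\Tc = \{ z \in \Cb^7 : \Real z_7 > F(\Real z_1, \dots, \Real z_6) \}
\]
has the following property. There are compact sets $K_\Lambda \subset \Tc$ and $K_\Lambda' \subset \Cb^7 \setminus \overline{\Tc}$ such that no convex domain in $\Cb^7$ which contains $K_\Lambda$ and misses $K'_\Lambda$ has a $\Lambda$-controlled metric.
\end{proposition}

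Fix such data for each integer $\Lambda \geq 1$. Given $n \geq 7$, let $\Uc_\Lambda$ be the set of bounded convex domains $\Omega \subset \Cb^n$ for which some injective complex affine map $\iota : \Cb^7 \to \Cb^n$ satisfies
\[
\iota(K_\Lambda) \subset \Omega \quad \text{and} \quad \iota(K'_\Lambda) \cap \overline{\Omega} = \emptyset.
\]

\begin{proposition}\label{prop:slices}
Each $\Uc_\Lambda$ is open. The intersection $\bigcap_\Lambda \Uc_\Lambda$ is dense, and it contains a domain with $C^\infty$ boundary which is strongly convex at all boundary points but one.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} and its corollaries assuming Propositions~\ref{prop:tube} and~\ref{prop:slices}]
Suppose that $\Omega \in \Uc_\Lambda$ has a $\Lambda$-controlled metric $g$. Holomorphic sectional curvature does not increase on passing to a complex submanifold, and $\rho_\Omega(z;v)$ depends only on $\Omega \cap (z + \Cb v)$. So $\iota^* g$ is a $\Lambda$-controlled metric on $\iota^{-1}(\Omega)$, which contradicts Proposition~\ref{prop:tube}. Hence every domain in $\bigcap_\Lambda \Uc_\Lambda$ satisfies $(\ast)$, and the theorem follows from Proposition~\ref{prop:slices}.

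Corollary~\ref{cor:pinched} now follows from Lemma~\ref{lem:schwarz}. The same lemma shows that a complete K\"ahler metric with $-B \leq H(g) \leq -1$ is $\Lambda$-controlled for an integer $\Lambda$ depending only on $n$ and $B$. The set $\Uc_\Lambda$ is open and dense, and strongly convex domains with real analytic boundary are dense. This gives Corollary~\ref{cor:nonuniform}.
\end{proof}

\begin{remark}
Here is an outline of the proof of Proposition~\ref{prop:tube}. On a tube, a controlled metric can be averaged so that it has a convex potential $u$ on the base. Call the rate at which $u$ decreases along a long segment, per unit of logarithmic length, the \emph{weight} of the segment. Along the generators of a circular cone, nonpositive curvature forces the average weight to be at least half of the weight in the transverse direction. On the other hand, the weight along the axis of the cone $\{t > \abs{x_2} + \abs{x_3}\}$, where $x_2,x_3 \in \Rb^2$, exceeds the sum of two generator weights by a definite amount. Together these facts increase a lower bound for the weight by a fixed constant. Three planar variables are enough to repeat this indefinitely, since their roles can be permuted from one scale to the next. But weights are bounded in terms of $\Lambda$.
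\end{remark}

Studying convex domains through their affine limits goes back to Frankel~\cite{F}, and curvature bounds were passed to such limits in~\cite{BGZ} by means of the Ricci flow. We use weak limits instead. Proposition~\ref{prop:slices} is a variant of the known construction of a single convex domain with many prescribed affine limits; compare~\cite{GZ}.

The dense $G_\delta$ set in Theorem~\ref{thm:main} has empty interior, as the following example shows.

\begin{example}\label{ex:polytope}
Let $\Omega = \{ \Real \ell_1 > 0, \dots, \Real \ell_m > 0\}$ be bounded, where the $\ell_j$ are complex affine. The metric $g = \sum_j \abs{d\ell_j}^2/(\Real \ell_j)^2$ is induced by a proper embedding into a product of $m$ half-planes. So it is complete and $H(g) \leq -c/m$ for an absolute constant $c>0$. Formula~\eqref{eq:R} below shows that $H(g)$ is bounded below.
\end{example}

Our argument needs seven variables, and it uses the K\"ahler condition through the potential. It leaves the following open.

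\begin{question}
Does every bounded convex domain in $\Cb^n$, $2 \leq n \leq 6$, have a complete K\"ahler metric of negatively pinched holomorphic sectional curvature? Does every bounded convex domain have a complete Hermitian metric with this property?
\end{question}

\section{Preliminaries}

\subsection{The Schwarz lemma}
We need two classical estimates, in which $c$ is an absolute constant. If $H(g) \leq -1$, then every holomorphic map $\varphi$ from the unit disc satisfies $g(\varphi'(0),\varphi'(0)) \leq c$ (Ahlfors~\cite{A}). If $g$ is a complete K\"ahler metric with Ricci curvature at least $-B$, where $B>0$, and $f$ is a holomorphic function with $\Real f > 0$, then $\abs{df}^2/(\Real f)^2 \leq cB g$ (Yau~\cite{Yau}). The following consequence is standard.

\begin{lemma}\label{lem:schwarz}
Let $g$ be a complete K\"ahler metric on a bounded convex domain $\Omega \subset \Cb^n$ with $H(g) \leq -1$. If either the Ricci curvature or $H(g)$ is at least $-B$, then $g$ is $\Lambda$-controlled for some $\Lambda$ depending only on $n$ and $B$.
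\end{lemma}

\begin{proof}
By polarization, a bound on $\abs{H(g)}$ bounds the full curvature tensor. So we may assume the Ricci bound. Ahlfors' estimate, applied to affine discs, gives $g_z(v,v) \leq c \rho_\Omega(z;v)^2$.

For the lower bound let $v \neq 0$, and pick $\zeta$ with $z + \zeta v \in \partial\Omega$ and $\abs{\zeta} = 1/\rho_\Omega(z;v)$. By convexity there is a complex affine function $f$ with $\Real f > 0$ on $\Omega$ and $f(z+\zeta v) = 0$. Then $\abs{df(v)}/\Real f(z) \geq \rho_\Omega(z;v)$, and Yau's estimate finishes the proof.
\end{proof}

\subsection{A linear form of the curvature condition}
Write $g(v,w) = \sum g_{i\bar j} v_i \overline{w}_j$ and $\partial_v = \sum v_k \partial/\partial z_k$, and let $\overline{\partial}_v$ be the conjugate operator. For a constant vector $v$, the coordinate expression of the curvature tensor gives
\begin{equation}\label{eq:R}
R(v,\bar v,v,\bar v) = -\partial_v\overline{\partial}_v\, g(v,v) + \max_{g(w,w)=1} \abs{(\partial_v g)(v,w)}^2.
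\end{equation}
Completing the square, we see that $H(g) \leq 0$ implies
\begin{equation}\label{eq:linear}
\partial_v\overline{\partial}_v\, g(v,v) + 2\Real \partial_v g(v,w) + g(w,w) \geq 0
\end{equation}
for all constant vectors $v,w$. This condition is linear in $g$. That is the reason why sums of metrics of nonpositive holomorphic sectional curvature keep this property~\cite{GR,W}.

\subsection{A cone in $\Rb^7$}\label{sec:cone}
We write points of $\Rb^7$ as $z = (x,t)$, where $x = (x_1,x_2,x_3) \in (\Rb^2)^3$ and $t \in \Rb$. We let $D_v$ denote the derivative along a constant vector $v$. Define
\[
N(x) = \abs{x_1} + \abs{x_2} + \abs{x_3}, \qquad \wh{x} = (x,N(x)), \qquad \nu = (0,1).
\]
Order $\Rb^7$ by declaring $z \leq z'$ when $z'-z$ lies in the convex cone $\{ t \geq N(x)\}$, and let $[z,z']$ denote the order interval. For $\theta$ in the unit circle of $\Rb^2$, let $b_i(\theta)$ be the vector $\wh{x}$, where $x_i = \theta$ and the other two components of $x$ vanish. Note that
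\begin{equation}\label{eq:b}
0 \leq b_i(\theta) \leq 2\nu.
\end{equation}
The symbol $\avg_\theta$ denotes the mean over the unit circle.

\begin{definition}
An \emph{$M$-profile} is a convex function $F : \Rb^6 \to \Rb$ with $N \leq F \leq N+M$. We set $\delta_F(x,t) = t - F(x)$ and $C_F = \{ \delta_F > 0\}$.
\end{definition}

For a profile $F$, the quotient $(F(x+sx')-F(x))/s$ increases to $N(x')$ as $s \to \infty$. So $F(x+x') \leq F(x) + N(x')$. It follows that $\delta_F$ is $2$-Lipschitz and nondecreasing for the order $\leq$. The function
\[
h(x,t) = t - \abs{x_1} = \delta_N(x,t) + \abs{x_2} + \abs{x_3}
\]
is also nondecreasing.

For $z \in C_N$ define the norm $\norm{v}_z = \inf\{ \lambda > 0 : -\lambda z \leq v \leq \lambda z\}$. The next lemma turns a Hessian bound into a gradient bound.

\begin{lemma}\label{lem:gradient}
Suppose $z_- \in C_N$, $\sigma \geq 1$ and $z_- \leq z_+ \leq \sigma z_-$. Let $u$ be smooth near $[z_-,2\sigma z_+]$, with $0 \leq D_v^2 u(z) \leq \Lambda \norm{v}_z^2$ for all $z$ in this set and all $v$. Then there is a function $\wt{u}$, differing from $u$ by a linear function, such that:
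\begin{enumerate}
\item $\abs{D_v \wt{u}(z)} \leq 6\Lambda \norm{v}_z$ for all $z \in [z_-,z_+]$ and all $v$,
\item $\abs{\wt{u}(z) - \wt{u}(z')} \leq 6\Lambda R$ whenever $z,z' \in [z_-,z_+]$, $z \leq Rz'$ and $z' \leq Rz$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize $\wt{u}$ so that its differential vanishes at $z_2 = 2\sigma z_+$. By Cauchy--Schwarz, $\abs{D_vD_w u(z)} \leq \Lambda\norm{v}_z\norm{w}_z$.

Let $z \in [z_-,z_+]$, and first suppose $0 \leq v \leq z$. Put $z_1 = z + \sigma v$ and $w = z_2 - z_1$, so that $0 \leq w \leq 2\sigma^2 z_1$. At $z + rv$ the norm of $v$ is at most $1/(1+r)$. At $z_1 + rw$ the norm of $v$ is at most $1/\sigma$, and the norm of $w$ is at most $(r + 1/(2\sigma^2))^{-1}$. Integrating from $z$ to $z_1$ and then to $z_2$ gives
\[
\abs{D_v\wt{u}(z)} \leq \Lambda \int_0^\sigma \frac{dr}{(1+r)^2} + \frac{\Lambda}{\sigma}\log(1+2\sigma^2) \leq 3\Lambda.
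\]
Any $v$ with $\norm{v}_z \leq 1$ is the difference of $(z+v)/2$ and $(z-v)/2$, which both lie in $[0,z]$. This proves (1). For (2), note that $z'-z$ has norm at most $R$ at every point of the segment from $z$ to $z'$.
\end{proof}

\section{Convex domains without admissible potentials}

In this section we prove a statement in real convex geometry from which Proposition~\ref{prop:tube} will follow. Fix $\Lambda \geq 1$.

\begin{definition}
Let $F$ be a profile. A smooth function $u$ on an open subset of $C_F$ is \emph{admissible} (with constant $\Lambda$) if, at every point $z$ of its domain:
\begin{enumerate}
\item[(P1)] $D_v^2u(z) \geq 0$ for all $v$, and $D_v^2u(z) \leq \Lambda$ whenever $z \pm v \in \overline{C}_F$,
\item[(P2)] $\Lambda^{-1} \leq -\delta_F(z) D_\nu u(z) \leq \Lambda$,
\item[(P3)] $(D_v^2 + D_w)^2 u(z) \geq 0$ for all $v,w \in \Rb^7$.
\end{enumerate}
\end{definition}

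\begin{theorem}\label{thm:real}
For every $\Lambda \geq 1$ there is a profile $F$ such that no function on $\{\delta_F > 1\}$ is admissible.
\end{theorem}

\subsection{The energy of a segment}
For an admissible function $u$, a vector $b \geq 0$, and a segment $\{z + rb : 0 \leq r \leq S\}$ in the domain of $u$, define
\begin{equation}\label{eq:energy}
E(z,b,S) = \int_0^S r\, D_b^2u(z+rb)\,dr = u(z) - u(z+Sb) + S D_bu(z+Sb).
\end{equation}
This is nonnegative, and it is unchanged when a linear function is added to $u$. Set
\[
E_i(z,S) = \avg_\theta E(z,b_i(\theta),S).
\]

\begin{lemma}\label{lem:vertical}
If $z + \tau\nu + rb$ is in the domain of $u$ for all $0 \leq \tau \leq \tau_0$ and $0 \leq r \leq S$, and $\delta_F(z) \geq 1$, then
\[
\abs{E(z+\tau_0\nu,b,S) - E(z,b,S)} \leq 3\Lambda\log(1+\tau_0).
\]
\end{lemma}

\begin{proof}
Let $z_\tau = z + \tau\nu$. Then
\[
\frac{d}{d\tau} E(z_\tau,b,S) = D_\nu u(z_\tau) - D_\nu u(z_\tau + Sb) + D_{Sb}D_\nu u(z_\tau+Sb).
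\]
At both points $\delta_F \geq 1+\tau$. So by (P2) each of the first two terms has absolute value at most $\Lambda/(1+\tau)$. At $z_\tau + Sb$, the upper bound in (P1) applies to the vectors $Sb$ and $(1+\tau)\nu$. By Cauchy--Schwarz the third term obeys the same bound.
\end{proof}

For an $M$-profile $F$ and $L > 0$, let
\[
\Sigma(F,M,L) = \{ z = (x,t) : \delta_F(z) > 1,\ h(z) < 3M,\ t < e^{2L} \}.
\]
From now on, $o(\cdot)$ and $O(\cdot)$ refer to the limit $L \to \infty$. The implied bounds may depend on $\Lambda$ and on the integer $k$ below. They never depend on $u$ or on the points under consideration.

\begin{proposition}\label{prop:induction}
Let $k \geq 0$ be an integer. For all large real $L$ there are a number $M_L \geq 2$, with $\log M_L = o(L)$, and an $M_L$-profile $F_L$ such that every admissible function on $\Sigma(F_L,M_L,L)$ satisfies
\[
E_1(2M_L\nu, e^L) \geq \frac{k}{2\Lambda} L - o(L).
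\]
\end{proposition}

Since $\log M_L = o(L)$, the segments involved lie in $\Sigma(F_L,M_L,L)$ when $L$ is large.

\begin{proof}[Proof of Theorem~\ref{thm:real} assuming Proposition~\ref{prop:induction}]
Let $b = b_1(\theta)$, $z = 2M_L\nu + rb$ and $v = \max\{r,1\}\, b$. By~\eqref{eq:b}, $z \pm v \geq (2M_L-2)\nu \geq M_L\nu$. So $z \pm v \in \overline{C}_{F_L}$, and (P1) gives $D_b^2u(z) \leq \Lambda/\max\{r,1\}^2$. Hence
\[
E_1(2M_L\nu,e^L) \leq \Lambda(L + 1/2).
\]
If $k > 2\Lambda^2$ and $L$ is large, this contradicts the lower bound in Proposition~\ref{prop:induction}. So there is no admissible function on $\Sigma(F_L,M_L,L)$, and therefore none on $\{\delta_{F_L} > 1\}$.
\end{proof}

\subsection{Inserting copies of a profile}
The next lemma places affine copies of two given profiles near every point of a long piece of the cone $\{t = \abs{x_1}\}$. In its statement and proof, $\wh{p}$ means $((p,0,0),\abs{p})$ for $p \in \Rb^2$.

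\begin{lemma}\label{lem:insert}
There is an absolute constant $A \geq 1$ with the following property. Let $L \geq 2$, let $m > 0$, and let $G_0,G_1$ be $m$-profiles. Then there is an $ALm$-profile $F$ such that, for every $i \in \{0,1\}$ and every $q \in \Rb^2$ with $\abs{q} \leq me^L$, there are $p \in \Rb^2$, $T \in \mathrm{GL}_2(\Rb)$ and an affine function $\ell : \Rb^2 \to \Rb$ satisfying:
\begin{enumerate}
\item if $\abs{\xi} \leq 6m$, then $\abs{T\xi} \leq \abs{p}$ and
\[
F(p+T\xi,x_2,x_3) = \ell(\xi) + G_i(\xi,x_2,x_3) \quad \text{for all } x_2,x_3 \in \Rb^2,
\]
\item $\wh{p} \leq A(\wh{q} + m\nu)$ and $\wh{q} \leq A(\wh{p} + m\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The statement is invariant under dilations of $\Rb^7$, so we may assume $m = 1/200$. Put $J = \lceil L \rceil + 1$ and $B = 10J+1$. For $x \in \Rb^2\setminus\{0\}$ let
\[
f(x) = \abs{x} - \log\abs{x} + B.
\]

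\emph{Cells.} Let $p \in \Rb^2$ with $\abs{p} \geq 2$. Put $\theta = p/\abs{p}$, and let $\theta^\perp$ be a unit vector orthogonal to $\theta$. The affine function tangent to $f$ at $p$ is
\[
\ell_p(x) = (1 - 1/\abs{p})\langle x,\theta\rangle + 1 - \log\abs{p} + B.
\]
Writing $s = \abs{x}/\abs{p}$ and $d = \abs{x} - \langle x,\theta\rangle$, we have
\[
\Delta_p(x) := f(x) - \ell_p(x) = (1-1/\abs{p})\, d + (s - 1 - \log s),
\]
and both summands are nonnegative. Define affine coordinates centered at $p$ by
\[
\xi_p(x) = \tfrac18(\alpha,\beta), \qquad \alpha = \frac{\langle x,\theta\rangle}{\abs{p}} - 1, \qquad \beta = \frac{\langle x,\theta^\perp\rangle}{\sqrt{\abs{p}}}.
\]
Then $\abs{\alpha} \leq s+1$. Also $\beta^2\abs{p} = d\,(\abs{x} + \langle x,\theta\rangle)$, so $\abs{\beta} \leq \sqrt{2ds} \leq d + s/2$. Since $\log s \leq s/2$, we have $s + d \leq 2(1+\Delta_p)$. Therefore
\begin{equation}\label{eq:xi}
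\abs{\xi_p} \leq (1+\Delta_p)/2.
\end{equation}
If $\abs{\xi_p(x)} \leq 6m$, then $\abs{\alpha},\abs{\beta} \leq 1/4$. In that case $d \leq 1/24$ and $s = 1 + \alpha + d/\abs{p} \in [3/4,4/3]$. Thus
\begin{equation}\label{eq:core}
\abs{\xi_p(x)} \leq 6m \quad \Longrightarrow \quad \Delta_p(x) \leq 1/2 \ \text{ and } \ \abs{x-p} \leq \abs{p}.
\end{equation}
Call $\{ x \neq 0: \Delta_p(x) \leq 4\}$ the \emph{cell} of $p$. On the cell, $e^{-5} < s < e^5$ and $d \leq 8$.

\emph{Definition of $F$.} For $1 \leq j \leq J$, choose a maximal subset $P_j$ of the circle $\{\abs{p} = e^{10j}\}$ whose cells are pairwise disjoint. It is finite by~\eqref{eq:core}. Cells belonging to different circles are automatically disjoint. For $p \in P_j$, let $i \in \{0,1\}$ have the parity of $j$, and set
\[
H_p(x_1,x_2,x_3) = \ell_p(x_1) + 1 + G_i(\xi_p(x_1),x_2,x_3).
\]
Let $F$ be the maximum of $N$ and all the $H_p$. It is convex. By~\eqref{eq:xi}, for $x_1 \neq 0$,
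\begin{equation}\label{eq:Hp}
1 - \Delta_p(x_1) \leq H_p(x_1,x_2,x_3) - \big(f(x_1) + \abs{x_2} + \abs{x_3}\big) \leq 2 - \Delta_p(x_1)/2.
\end{equation}
So $H_p \leq N + B + 2$ when $\abs{x_1} \geq 1$. By convexity in $x_1$, $H_p \leq N + B + 3$ everywhere. Since $B + 3 \leq 22L$, the function $F$ is an $ALm$-profile for any $A \geq 4400$.

Suppose $p \in P_j$ and $\abs{\xi_p(x_1)} \leq 6m$. By~\eqref{eq:core}, $x_1$ lies in the cell of $p$, so it lies outside all the other chosen cells. The middle term of~\eqref{eq:Hp} is then positive for $p$ and negative for every other chosen point. Moreover $f(x_1) \geq \abs{x_1}$, since $\log\abs{x_1} \leq B$. Hence $F = H_p$ at $(x_1,x_2,x_3)$. This proves (1) for $p$ and for $i \equiv j \bmod 2$, where $\xi \mapsto p + T\xi$ is the inverse of $\xi_p$.

\emph{Choice of $p$.} Given $i$ and $q$, let $j$ be the least positive integer with $j \equiv i \bmod 2$ and $R := e^{10j} \geq \abs{q}$. Then $j \leq J$ and $R \leq e^{20}\max\{1,\abs{q}\}$. Write $q = \abs{q}\theta'$ with $\abs{\theta'} = 1$, and let $q' = R\theta'$. By~\eqref{eq:b},
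\[
\wh{q} \leq \wh{q'} \leq e^{20}(\wh{q} + 2\nu).
\]
By maximality, the cell of $q'$ meets the cell of some $p = R\theta \in P_j$. A common point $x$ satisfies $\big|x/\abs{x} - \theta\big|^2 = 2d/\abs{x} \leq 16e^5/R$, and the same bound holds for $\theta'$. So $\abs{\theta-\theta'}^2 \leq 64e^5/R$. Since $\abs{2\theta - \theta'}^2 = 1 + 2\abs{\theta-\theta'}^2$, we get $\abs{2p - q'} \leq R + 64e^5$. In other words $\wh{q'} \leq 2\wh{p} + 64e^5\nu$. By symmetry $\wh{p} \leq 2\wh{q'} + 64e^5\nu$. This proves (2) for a suitable absolute constant $A$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:induction}}
We induct on $k$. For $k = 0$ take $F_L = N$ and $M_L = 2$.

Assume the proposition holds for $k$, and put $c = k/(2\Lambda)$. Let $L$ be large and set $l = \sqrt{L}$. Let $m$ be the number and $G$ the $m$-profile which the inductive hypothesis provides for the parameter $l$. Define
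\[
\mu = (AL)^2m, \qquad y_0 = L\mu, \qquad S = e^l, \qquad M = S^4.
\]
Then
\begin{equation}\label{eq:sizes}
\log y_0 = o(l) \quad \text{and} \quad \log M = 4l = o(L).
\end{equation}

Apply Lemma~\ref{lem:insert} to $G_0 = G_1 = G$, with the third variable playing the role of the first. This gives an $ALm$-profile $G'$. Then apply the lemma as stated to the $ALm$-profiles
\[
G_0(x) = G'(x_2,x_1,x_3) \quad \text{and} \quad G_1(x) = G'(x_3,x_1,x_2).
\]
This gives a $\mu$-profile $F$, which is in particular an $M$-profile. We will show that $F$ and $M$ satisfy the proposition for $k+1$. Let $u$ be admissible on $\Sigma = \Sigma(F,M,L)$.

We first apply the inductive hypothesis to the inserted copies of $G$.

\begin{lemma}\label{lem:copies}
Let $\{i,j\} = \{2,3\}$. Let $q \in \Rb^6$ satisfy $\abs{q_1} \leq e^L$, $q_i = 0$ and $\abs{q_j} \leq S$. Then there is $p \in \Rb^6$ with
\begin{equation}\label{eq:close}
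(2A)^{-1}(\wh{q} + y_0\nu) \leq \wh{p} + y_0\nu \leq 2A(\wh{q} + y_0\nu)
\end{equation}
and $E_i(\wh{p} + y_0\nu, S) \geq cl - o(l)$.
\end{lemma}

\begin{proof}
The first application of Lemma~\ref{lem:insert} associates $p_j, T_j,\ell_j$ to $q_j$. The second, for the profile $G'(x_i,x_1,x_j)$, associates $p_1,T_1,\ell_1$ to $q_1$. Put $p_i = 0$. Adding the inequalities in part (2) of that lemma gives $\wh{p} \leq A(\wh{q} + 2\mu\nu)$ and $\wh{q} \leq A(\wh{p} + 2\mu\nu)$. These imply~\eqref{eq:close}. Part (2) also gives $\abs{p_1} \leq A(e^L+\mu)$ and $\abs{p_j} \leq A(S+\mu)$.

Define an affine automorphism $\Phi(\xi,\tau) = (x,t)$ of $\Rb^7$ by
\[
x_i = \xi_1, \quad x_1 = p_1 + T_1\xi_2, \quad x_j = p_j + T_j\xi_3, \quad t = \tau + \ell_1(\xi_2) + \ell_j(\xi_3).
\]
Its linear part fixes $\nu$ and sends $b_1(\theta)$ to $b_i(\theta)$. By construction,
\begin{equation}\label{eq:copy}
\delta_F \circ \Phi = \delta_G \quad \text{on} \quad \Pi = \{ (\xi,\tau) : \abs{\xi_2}, \abs{\xi_3} \leq 6m\}.
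\end{equation}

We claim that $u \circ \Phi$ is defined, and admissible for $G$, on $\Sigma' = \Sigma(G,m,l)$. Let $\zeta \in \Sigma'$. Then $\zeta \in \Pi$, and $z = \Phi(\zeta) = (x,t)$ satisfies
\[
1 < \delta_F(z) < 3m, \qquad \abs{x_i} < S^2, \qquad \abs{x_j} \leq 2\abs{p_j}, \qquad \abs{x_1} \leq 2\abs{p_1}.
\]
So for $L$ large,
\[
h(z) \leq 3m + \mu + \abs{x_i} + \abs{x_j} < M \quad \text{and} \quad t \leq \abs{x_1} + M < e^{2L}.
\]
Thus $z \in \Sigma$. Now suppose $\zeta \pm v \in \overline{C}_G$. Then $0 \leq \zeta \pm v \leq 2\zeta$, so $h(\zeta \pm v) < 6m$ and $\zeta \pm v \in \Pi$. By~\eqref{eq:copy}, $\Phi(\zeta \pm v) \in \overline{C}_F$. This gives (P1). Property (P2) follows from~\eqref{eq:copy}, and (P3) is affinely invariant. The claim is proved.

The inductive hypothesis now yields $E_i(\Phi(2m\nu),S) \geq cl - o(l)$. We have $\Phi(2m\nu) = \wh{p} + y\nu$ with $0 < y \leq 2m+\mu \leq y_0$. The points $\wh{p} + y'\nu + rb_i(\theta)$ with $y \leq y' \leq y_0$ and $0 \leq r \leq S$ all lie in $\Sigma$. By Lemma~\ref{lem:vertical} and~\eqref{eq:sizes}, replacing $y$ by $y_0$ changes the energy by $o(l)$.
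\end{proof}

Next we add up the contributions of the variables $x_2$ and $x_3$.

\begin{lemma}\label{lem:drop}
Let $a = (a_1,0,0)$ with $\abs{a_1} \leq e^L$, and let $z_0 = \wh{a} + y_0\nu$. Then
\[
u(z_0) - u(z_0 + S\nu) \geq \left(2c + \Lambda^{-1}\right) l - o(l).
\]
\end{lemma}

\begin{proof}
Set $z_- = z_0/(2A)$, $z_+ = 10A(z_0 + S\nu)$ and $\sigma = 40A^2S$. Since $\nu \leq z_0$, we have $z_- \leq z_+ \leq \sigma z_-$. On $[z_-,2\sigma z_+]$, monotonicity gives
\[
\delta_N \geq y_0/(2A) \geq 2\mu, \qquad h = O(S^2), \qquad t = O(Se^L).
\]
So this order interval lies in $\Sigma$.

If $\delta_N(z) \geq 2\mu$ and $\norm{v}_z \leq 1$, then $z \pm v/2 \geq z/2$, so $z \pm v/2 \in \overline{C}_F$. Thus (P1) gives
\begin{equation}\label{eq:hess}
0 \leq D_v^2u(z) \leq 4\Lambda\norm{v}_z^2 \quad \text{for all } v \text{ and all } z \in \Sigma \text{ with } \delta_N(z) \geq 2\mu.
\end{equation}
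Let $\wt{u}$ be given by Lemma~\ref{lem:gradient}. By~\eqref{eq:b} and~\eqref{eq:close}, all points at which $\wt{u}$ is evaluated below lie in $[z_-,z_+]$.

Consider the pair $(i,q) = (2,a)$, or one of the pairs $(i,q) = (3,(a_1,S\theta,0))$. Let $p$ be given by Lemma~\ref{lem:copies}, and let $z = \wh{p} + y_0\nu$. For $b = b_i(\theta')$ we have $\norm{Sb}_{z+Sb} \leq 1$. So~\eqref{eq:energy} and Lemma~\ref{lem:gradient}(1) give
\[
E(z,b,S) = \wt{u}(z) - \wt{u}(z+Sb) + O(1).
\]
By~\eqref{eq:close} and Lemma~\ref{lem:gradient}(2), replacing $p$ by $q$ changes the right-hand side by $O(1)$. Hence
\[
\wt{u}(\wh{q} + y_0\nu) - \avg_{\theta'} \wt{u}\big(\wh{q} + y_0\nu + Sb_i(\theta')\big) \geq cl - o(l).
\]
Add the inequality for the first pair to the mean over $\theta$ of the inequalities for the other pairs. With $z_{\theta,\theta'} = z_0 + Sb_2(\theta) + Sb_3(\theta')$, the result is
\begin{equation}\label{eq:two}
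\wt{u}(z_0) - \avg_{\theta,\theta'} \wt{u}(z_{\theta,\theta'}) \geq 2cl - o(l).
\end{equation}

Now let $z = z_{\theta,\theta'}$. Since $u - \wt{u}$ is linear,
\begin{align*}
u(z_0) - u(z_0+S\nu) = {} & \big[\wt{u}(z_0) - \wt{u}(z)\big] + \big[u(z) - u(z+S\nu)\big] \\
& + \big[\wt{u}(z+S\nu) - \wt{u}(z_0+S\nu)\big].
\end{align*}
We have $\delta_F(z) \leq \delta_N(z) = y_0$. So by (P2) the second bracket is at least
\[
\Lambda^{-1}\log(1+S/y_0) = \Lambda^{-1}l - o(l).
\]
The third bracket is $O(1)$, because $z_0 + S\nu \leq z + S\nu \leq 5(z_0+S\nu)$. Averaging over $\theta,\theta'$ and using~\eqref{eq:two} finishes the proof.
\end{proof}

The curvature condition (P3) enters through the next lemma. Define
\[
W(r,y) = \avg_\theta u\big(rb_1(\theta) + y\nu\big).
\]

\begin{lemma}\label{lem:curv}
If $M \leq r \leq e^L$, then
\[
W(r,y_0) - W(r,y_0+S) \leq 2\int_{y_0}^{y_0+S} r^2W_{rr}(r,y)\,\frac{dy}{y} + O(1).
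\]
\end{lemma}

\begin{proof}
Let $U(x_1,t)$ be the mean of $u(x_1,0,0,t)$ over rotations of $x_1$. Then $U(x_1,t) = W(\abs{x_1}, t - \abs{x_1})$. We work at points $((r,0),r+y)$ with $M \leq r \leq e^L$ and $y_0 \leq y \leq y_0+S$. There $U$ inherits (P3) and~\eqref{eq:hess} for vectors in $\Rb^2 \times \Rb$.

Let $v = ((0,1),0)$ and $b = ((1,0),1)$. On the plane formed by these points, $D_b = \partial_r$ and $D_\nu = \partial_y$. Rotation invariance gives
\[
D_v^2U = \omega := \frac{W_r - W_y}{r} \qquad \text{and} \qquad D_v^4U = \frac{3(\omega_r - \omega_y)}{r}.
\]
Put $\epsilon = y/r \leq 1$ and
\[
X = r^2W_{rr}, \quad Y = y^2W_{yy}, \quad Z = ryW_{ry}, \quad Q = ry\,\omega, \quad P = -yW_y.
\]
The vectors $rb$, $y\nu$ and $\sqrt{ry}\,v$ have norm at most $1$ at our point. So $X$, $Y$, $Z$ and $Q$ are $O(1)$ by~\eqref{eq:hess}. Also $P = O(1)$ by (P2), since $\delta_F \geq y - \mu \geq y/2$ on the circle over which we average.

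At the given point, apply (P3) to $v$ and the constant vector $w = \nu/r + 2b/y$. We compute
\begin{align*}
r^2y^2\, D_v^4U &= 3(\epsilon^2X - 2\epsilon Z + Y - \epsilon Q), \\
2r^2y^2\, D_wD_v^2U &= 2(\epsilon Z - Y) + 4(\epsilon X - Z - Q), \\
r^2y^2\, D_w^2U &= Y + 4Z + 4X.
\end{align*}
The sum of these is nonnegative, so
\[
2Q - Y \leq 2X + O(\epsilon).
\]
On the other hand, $yQ_y = Q + \epsilon Z - Y$ and $yP_y = P - Y$. Hence $2Q - Y = P + y\,\partial_y(2Q-P) + O(\epsilon)$, and
\[
P + y\,\partial_y(2Q - P) \leq 2X + O(\epsilon).
\]
Integrate against $dy/y$ over $[y_0,y_0+S]$. The first term gives $W(r,y_0) - W(r,y_0+S)$. The second gives $O(1)$, and the error term gives $O(S/r) = O(1)$.
\end{proof}

We can now complete the induction. Average Lemma~\ref{lem:drop} over the circle $\abs{a_1} = r$ and apply Lemma~\ref{lem:curv}. For $M \leq r \leq e^L$ this gives
\[
\int_{y_0}^{y_0+S} r^2W_{rr}\,\frac{dy}{y} \geq \left(c + \frac{1}{2\Lambda}\right) l - o(l).
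\]
Integrate against $dr/r$ over $[M,e^L]$, which has measure $L - 4l$:
\begin{equation}\label{eq:double}
\int_{y_0}^{y_0+S}\left( \int_M^{e^L} rW_{rr}\,dr\right)\frac{dy}{y} \geq \left(c + \frac{1}{2\Lambda}\right) lL - o(lL).
\end{equation}
For each $y \in [y_0,y_0+S]$, property (P1) and Lemma~\ref{lem:vertical} give
\[
\int_M^{e^L} rW_{rr}\,dr \leq E_1(y\nu,e^L) \leq E_1(2M\nu,e^L) + 3\Lambda\log(1+2M).
\]
Since $\log(1+S/y_0) \leq l$ and $\log M = o(L)$, it follows from~\eqref{eq:double} that
\[
E_1(2M\nu,e^L) \geq \frac{k+1}{2\Lambda}L - o(L).
\]
This proves Proposition~\ref{prop:induction}, and with it Theorem~\ref{thm:real}. \qed

\section{Proof of Proposition~\ref{prop:tube}}

Let $F$ be the profile given by Theorem~\ref{thm:real} for the constant $4\Lambda$. It is Lipschitz, and it attains its minimum because $F \geq N$. Let $\Tc = C_F + i\Rb^7$.

Suppose that no compact sets have the required property. Exhaust $\Tc$ and $\Cb^7 \setminus \overline{\Tc}$ by compact sets. We obtain convex domains $\Omega_j$ with $\Lambda$-controlled metrics $g_j$ such that each compact subset of $\Tc$ is eventually contained in $\Omega_j$, and each point outside $\overline{\Tc}$ is eventually outside $\Omega_j$. From these we will construct a function on $\{\delta_F > 1\}$ which is admissible with constant $4\Lambda$.

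\subsection{Passing to the limit}
Let $z \in \Tc$, and consider the closed disc $\{z + \zeta v : \abs{\zeta} \leq 1/\lambda\}$. If $\lambda > \rho_\Tc(z;v)$, it is a compact subset of $\Tc$. If $0 < \lambda < \rho_\Tc(z;v)$, then by convexity it contains a point outside $\overline{\Tc}$. So $\rho_{\Omega_j} \to \rho_\Tc$ pointwise on $\Tc \times \Cb^7$.

On each compact subset of $\Tc$, the coefficients of $g_j$ are uniformly bounded for $j$ large. A subsequence therefore converges weak-$*$ in $L^\infty_{\rm loc}(\Tc)$ to a Hermitian form $g$. In the sense of distributions, $g$ satisfies~\eqref{eq:linear}, the K\"ahler condition $\partial_k g_{i\bar j} = \partial_i g_{k\bar j}$, and the bounds
\begin{equation}\label{eq:limit}
\Lambda^{-1}\rho_\Tc(\,\cdot\,;v)^2 \leq g(v,v) \leq \Lambda\rho_\Tc(\,\cdot\,;v)^2.
\end{equation}
These conditions are convex, weak-$*$ closed, and invariant under translation by $i\Rb^7$. Average $g$ over the translations in $i[-R,R]^7$, and take a weak-$*$ limit along a sequence $R \to \infty$. By~\eqref{eq:limit} the translates of $g$ are locally uniformly bounded, so the limit is translation invariant. Thus we may assume that $g$ depends only on the real part of the point.

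View $\gamma = (\Real g_{i\bar j})$ as a field of symmetric bilinear forms on $C_F$. The K\"ahler condition implies that $D_k\gamma_{ij}$ is symmetric in $i,j,k$. For real $v$, the operators $\partial_v$ and $\overline{\partial}_v$ act on $g$ as $\frac12D_v$. So~\eqref{eq:linear}, applied to the real vectors $v$ and $w/2$, becomes
\begin{equation}\label{eq:gamma}
D_v^2\gamma(v,v) + 2D_v\gamma(v,w) + \gamma(w,w) \geq 0.
\end{equation}
Finally, for $z \in C_F$ and real $v$ we have $\rho_\Tc(z;v) = \inf\{\lambda > 0 : z \pm v/\lambda \in C_F\}$. In particular $\rho_\Tc(z;\nu) = 1/\delta_F(z)$.

\subsection{Constructing the potential}
Convolve $\gamma$ with a smooth probability density supported in the ball of radius $1/8$. Since $\delta_F$ is $2$-Lipschitz, the result is defined and smooth on the convex set $\{\delta_F > 1\}$. Its first derivatives are totally symmetric, so it is the Hessian of a smooth convex function $u$. Inequality~\eqref{eq:gamma} is preserved by convolution, and it gives (P3).

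Suppose $\delta_F(z) > 1$, $z \pm v \in \overline{C}_F$ and $\abs{\eta} \leq 1/8$. Then $z + 2\eta \in C_F$, so the midpoints $z + \eta \pm v/2$ lie in $C_F$. Thus $\rho_\Tc(z+\eta;v) \leq 2$, and~\eqref{eq:limit} gives $D_v^2u(z) \leq 4\Lambda$. This is (P1).

Similarly, $\delta_F(z+\eta)$ lies between $\delta_F(z)/2$ and $2\delta_F(z)$. So
\begin{equation}\label{eq:utt}
(4\Lambda)^{-1} \leq \delta_F^2\, D_\nu^2u \leq 4\Lambda.
\end{equation}
Hence $D_\nu u(x,t)$ has a finite limit as $t \to \infty$. By (P1) and the Lipschitz bound on $\delta_F$, the Hessian of $u$ has Euclidean norm at most $16\Lambda/\delta_F^2$. So this limit does not depend on $x$. After subtracting a multiple of $t$ from $u$, we may assume that it is zero. Integrating~\eqref{eq:utt} from $t$ to $\infty$ then gives (P2) with constant $4\Lambda$.

Thus $u$ is admissible with constant $4\Lambda$, contradicting the choice of $F$. \qed

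\section{Proof of Proposition~\ref{prop:slices}}

For convex domains, containing a given compact set is an open condition in the Hausdorff distance. So is having closure disjoint from a given compact set. Hence $\Uc_\Lambda$ is open.

Write points of $\Cb^n$ as $z = (\zeta,s)$, where $s = \Real z_n$ and $\zeta = (z_1,\dots,z_{n-1},\Imag z_n) \in \Rb^{2n-1}$.

\begin{lemma}\label{lem:flat}
There is a smooth convex function $a : \Rb^{2n-1} \to [0,\infty)$, vanishing to infinite order at $0$ and with positive definite Hessian elsewhere, such that every bounded convex domain which coincides with $\{ s > a(\zeta)\}$ near $0$ belongs to $\bigcap_\Lambda \Uc_\Lambda$.
\end{lemma}

\begin{proof}
For each integer $\Lambda$, translate the data of Proposition~\ref{prop:tube} so that the function $F$ attains the minimum value $0$ at the origin. This does not change $\Uc_\Lambda$. Let $\varphi_1,\varphi_2,\dots$ be a sequence in which each of these functions occurs infinitely often. Mollifying $\max\{\varphi_j - 1/(2j),0\}$ gives a smooth convex function $f_j \geq 0$ which vanishes near $0$ and satisfies $\abs{f_j - \varphi_j} \leq 1/j$.

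Fix a smooth convex function $\chi : \Rb \to [0,\infty)$ with $\chi = 0$ on $(-\infty,1]$ and $\chi' > 0$ on $(1,\infty)$. Let $x = (\Real z_1,\dots,\Real z_6)$ and define
\[
a_j(\zeta) = f_j(x/r_j) + \chi\big(\abs{\zeta}^2/(jr_j)^2\big).
\]
Here $r_j \in (0,1/j^2]$ is chosen inductively so that $a_1,\dots,a_{j-1}$ vanish on $\{\abs{\zeta} \leq jr_j\}$. Put $\epsilon_0 = 1$. Choose $0 < \epsilon_j \leq \min\{r_j,\epsilon_{j-1}\}$ so that $\epsilon_ja_j$ has $C^j$ norm at most $2^{-j}\epsilon_{j-1}$ on $\{\abs{\zeta} \leq j\}$. Then $a = \sum_{j \geq 1} \epsilon_ja_j$ is smooth and convex, and it vanishes to infinite order at $0$. The Hessian of $a_j$ is positive definite where $\abs{\zeta} > jr_j$. So the Hessian of $a$ is positive definite away from $0$.

Define $\iota_j : \Cb^7 \to \Cb^n$ by
\[
\iota_j(w) = (r_jw_1,\dots,r_jw_6,0,\dots,0,\epsilon_jw_7).
\]
If $\abs{w} \leq j$ and $\iota_j(w) = (\zeta,s)$, then $\abs{\iota_j(w)} \leq jr_j \leq 1/j$ and
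\[
\abs{ \frac{s - a(\zeta)}{\epsilon_j} - \big( \Real w_7 - \varphi_j(\Real w_1,\dots,\Real w_6) \big) } \leq \frac1j + 2^{-j}.
\]
Given $\Lambda$, take a large $j$ for which $\varphi_j$ is the corresponding function. Then $s - a(\zeta)$ is positive on $\iota_j(K_\Lambda)$ and negative on $\iota_j(K_\Lambda')$. Both sets lie in any prescribed neighborhood of $0$ once $j$ is large enough. The lemma follows.
\end{proof}

To obtain the smooth example, let
\[
\Omega = \big\{ z \in \Cb^n : a(\zeta) - s + \chi(4\abs{z}^2) < 0 \big\}.
\]
The defining function is smooth and convex, tends to $+\infty$ at infinity, and is negative at $(\zeta,s) = (0,1/4)$. So $\Omega$ is a bounded convex domain with $C^\infty$ boundary. Where $\abs{z} > 1/2$, the Hessian of the defining function is positive definite. At a boundary point with $0 < \abs{z} \leq 1/2$ we have $\zeta \neq 0$, and the $s$-direction is transverse to $\partial\Omega$. So the Hessian is positive definite on the tangent space there as well. Thus $\Omega$ is strongly convex at every boundary point except $0$. By Lemma~\ref{lem:flat}, $\Omega \in \bigcap_\Lambda \Uc_\Lambda$.

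For density it is enough to approximate a bounded open polytope $P$. After a complex affine change of coordinates, $P$ coincides with $\{s > 0\}$ near $0$. For $R$ large let
\[
P_R = P \cap \{ s > R\,a(\zeta/R)\}.
\]
Since $a$ and its differential vanish at $0$, we have $P_R \to P$ as $R \to \infty$. The dilate $R^{-1}P_R$ coincides with $\{s > a(\zeta)\}$ near $0$, and each $\Uc_\Lambda$ is invariant under complex affine automorphisms. So $P_R \in \bigcap_\Lambda\Uc_\Lambda$. \qed

\end{document}
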